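# THE LOCALLY ANALYTIC VECTORS OF UNIVERSAL UNITARY COMPLETIONS FOR $\mathrm{GL}_2(F)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a finite extension of $\mathbb Q_p$. We determine the locally analytic vectors of the universal unitary completion of every irreducible principal series of $\mathrm{GL}_2(F)$, whether locally analytic, partially algebraic or locally algebraic. We also describe their higher derived functors. For $F=\mathbb Q_p$ the answer was conjectured by Berger–Breuil and Emerton, and proved by Colmez, Liu and Liu–Xie–Zhang with $(\varphi,\Gamma)$-modules. We deduce that, for $F\neq\mathbb Q_p$, such a completion is admissible only when it is zero or ordinary.

## 1. Introduction

In the $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$, the Banach space attached to a generic trianguline representation is the universal unitary completion $\widehat I$ of a principal series $I$. Berger–Breuil [BB] and Colmez [Co1] showed that it is non-zero and admissible. Berger–Breuil and Emerton [Em2] conjectured that its locally analytic vectors form an extension of two principal series. This was proved by Liu [Li], Liu–Xie–Zhang [LXZ] and Colmez [Co2]. All these proofs go through $(\varphi,\Gamma)$-modules.

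For a finite extension $F$ of $\mathbb Q_p$, Breuil [Br] assembled constituents of principal series into a representation which should lie inside the Banach space of a crystalline representation. De Ieso [DI1] described the completions of these constituents as quotients of spaces of $C^r$ functions. His description leaves open what these quotients contain, and even whether they vanish. Non-vanishing was obtained under various restrictions in [Vi, KdS, DI2, As, CEG]. The families of admissible completions found by Paškūnas [Pas] suggested that $\widehat I$ is too large to be admissible. On its analytic vectors, the closest result we know is [Br, Theorem 7.1], which maps a somewhat larger principal series into $\widehat I$.

The aim of this article is to compute these vectors for every $F$. The second principal series, which is present at every positive slope for $\mathbb Q_p$, appears in general only beyond an explicit threshold. For generic weights it moves to cohomological degree $[F:\mathbb Q_p]-1$. The proof is local and uses no Galois representations.

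### 1.1. Notation

Let $p$ be any prime. The field $F$ has degree $d$, ramification index $e$, uniformizer $\pi$ and residue field of order $q$. The coefficient field $E$ is finite over $\mathbb Q_p$, with uniformizer $\varpi$, and $S=\mathrm{Hom}(F,E)$ has $d$ elements. We normalize the valuation $v$ of $\overline{\mathbb Q}_p$ by $v(\pi)=1$, so that $v(q)=d$. Put
$$|z|_F=q^{-v(z)}\in E,\qquad \varepsilon(z)=|z|_F\prod_{\tau\in S}\tau(z).$$

We write $\mathbb N=\mathbb Z_{\ge0}$, $z_\tau=\tau(z)$ and $\partial_\tau=\partial/\partial z_\tau$. For $m\in\mathbb N^S$, put $z^m=\prod z_\tau^{m_\tau}$ and $|m|=\sum m_\tau$. The indicator of $T\subset S$ is $1_T\in\mathbb N^S$.

Let $G=\mathrm{GL}_2(F)$ and $K=\mathrm{GL}_2(\mathcal O_F)$, and let $\bar B$ be the lower triangular subgroup. Put $\mathfrak g=\mathrm{Lie}(G)\otimes_{\mathbb Q_p}E=\bigoplus_\tau\mathfrak g_\tau$, and define $\bar{\mathfrak b}$ likewise. "Locally analytic" means locally $\mathbb Q_p$-analytic. We write $\Pi^{\rm an}$ for the locally analytic vectors of $\Pi$, and $\widehat I$ for the universal unitary completion of $I$ in the sense of [Em1].

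### 1.2. Statement of the results

Fix a unitary character $\omega$ of $F^\times$. For a continuous character $\chi:F^\times\to E^\times$, put $\eta=\omega\chi^{-2}$. Let $P(\chi)$ be the space of locally analytic $f:F\to E$ such that $\eta(z)f(1/z)$ extends analytically at $0$, with the action
$$\left(\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}f\right)(z)=\chi(\alpha\delta-\beta\gamma)\,\eta(\alpha-\gamma z)\,f\Big(\frac{\delta z-\beta}{\alpha-\gamma z}\Big).\tag{1}$$
These are the locally analytic principal series with central character $\omega$. The *slope* of $\chi$ is $r=-v(\chi(\pi))$.

Write $\eta(z)=\prod z_\tau^{w_\tau}$ near $1$, and put $J=\{\tau: w_\tau\notin\mathbb N\}$. For $\tau\notin J$, put $k_\tau=w_\tau+1$. For $T\subset S\setminus J$, put
$$k_T=\sum_{\tau\in T}k_\tau,\qquad \chi_T=\chi\prod_{\tau\in T}\tau^{k_\tau},\qquad \chi_T^*=\omega\varepsilon\chi_T^{-1}.$$
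These two characters have slopes $r-k_T$ and $k_T-r$. For $J\subset J_1\subset S$, put
$$I(\chi,J_1)=\bigcap_{\tau\notin J_1}\ker\partial_\tau^{k_\tau}\subset P(\chi),\qquad I(\chi)=I(\chi,J).$$
Up to twist, the $I(\chi,J_1)$ are the representations of [DI1].

Call $\chi$ *special* if $J=\emptyset$ and $\eta$ is $z^w$ or $z^w|z|_F^{-2}$. Otherwise $I(\chi)$ is topologically irreducible. Every irreducible subquotient of a principal series is of this form, apart from the finite-dimensional ones and their tensor products with the Steinberg representation.

If $r<0$, the completion of $I(\chi)$ is zero. If $J=\emptyset$ and $\chi$ is not special, the smooth intertwining operator gives $I(\chi)\simeq I(\chi_S^*)$. For non-special $\chi$ we therefore lose nothing by assuming:

**(H)** $\chi$ is not special, $r\geq0$, and $2r\le k_S$ if $J=\emptyset$.

As in [DI1], put $J'=J\sqcup\{\tau\notin J:k_\tau>r\}$. Call $\sigma\in S$ *distinguished* if
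$$J\subset\{\sigma\}\qquad\text{and}\qquad r>k_{S\setminus\sigma}.$$
Under (H), a distinguished $\sigma$ satisfies $J'=\{\sigma\}$, so there is at most one.

**Theorem 1.1.** *Assume (H), and let $I=I(\chi)$. The map $I\to\widehat I$ is injective.*

*(i) If no embedding is distinguished, then $\widehat I^{\,\rm an}\simeq I(\chi,J')$.*

*(ii) If $\sigma$ is distinguished, there is a non-split exact sequence of continuous $G$-maps*
$$0\to I(\chi,\{\sigma\})\to\widehat I^{\,\rm an}\to I(\chi^*_{S\setminus\sigma},\{\sigma\})\to0 .$$

This is the degree zero part of a statement on the derived functors $\mathcal R^i$ of $\Pi\mapsto\Pi^{\rm an}$. Consider the two truncated Bernstein–Gelfand–Gelfand complexes
$$(\mathcal K^+)^i=\bigoplus_{|T|=i,\ k_T\le r}P(\chi_T),\qquad (\mathcal K^-)^i=\bigoplus_{|T|=d-i,\ k_T<r}P(\chi_T^*).$$
Here $T\subset S\setminus J$, and the differentials are the $\partial_\tau^{k_\tau}$ with Koszul signs.

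**Theorem 1.2.** *If $\chi$ is not special and $I=I(\chi)$, there is an exact sequence of continuous $G$-maps*
$$\cdots\to H^i(\mathcal K^-)\to H^i(\mathcal K^+)\to\mathcal R^i(\widehat I)\to H^{i+1}(\mathcal K^-)\to\cdots$$
*For $r\ge0$, the map $H^0(\mathcal K^+)\to\widehat I^{\,\rm an}$ extends the canonical map on $I$.*

It follows that the admissibility theorem of Berger–Breuil and Colmez is specific to $\mathbb Q_p$.

**Theorem 1.3.** *Assume (H) and $F\ne\mathbb Q_p$. Then $\widehat{I(\chi)}$ is admissible if and only if $r=0$. If $r>0$, it has no non-zero admissible closed subrepresentation.*

**Corollary 1.4.** *For $I_1,I_2$ as in Theorem 1.1, we have $\mathrm{Hom}_G(\widehat I_1,\widehat I_2)=\mathrm{Hom}_G(I_1,I_2)$. If $I_1$ is locally algebraic, it is the whole space of locally algebraic vectors of $\widehat I_1$.*

The completions of the reducible $I(\chi,J_1)$ are successive extensions of those above (Corollary 4.3). We do not treat special characters, nor the topological irreducibility of $\widehat I$.

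### 1.3. Plan of the article

Section 2 contains a uniform version of Lazard's comparison theorem and a criterion for non-admissibility. In Section 3 we relate $\mathcal K^\pm$ to truncated de Rham complexes on $\mathbf P^1(F)$. In Section 4 we resolve $\widehat I$ by a two-term complex on the tree, and cut this complex into an outward and an inward part. In Section 5 we compute the derived analytic vectors of both parts and prove the theorems. We end with examples.

## 2. Preliminaries

### 2.1. Derived locally analytic vectors

For $h\ge3$, let $H_h=1+p^hM_2(\mathcal O_F)$. It lies in the affinoid group $\mathbb H_h$ over $E$ with $\mathbb C_p$-points $\prod_\tau(1+p^{h-2}M_2(\mathcal O_{\mathbb C_p}))$. For a bounded complex $X$ of Banach representations of $K$, put
$$\mathcal R^i(X)=\varinjlim_h H^i\big(H_h,X\widehat\otimes\mathcal O(\mathbb H_h)\big).$$
The cohomology is continuous, and $(u\phi)(g)=u\,\phi(u^{-1}g)$. By cofinality these are the functors of [Pan, §2.2]. We give them the inductive limit topology.

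Short exact sequences give long exact sequences, and quasi-isomorphisms give isomorphisms. If $G$ acts on $X$, it acts on $\mathcal R^i(X)$ by conjugation. On the $h$-th term, the resulting action of $H_h$ is right translation on $\mathcal O(\mathbb H_h)$.

We have $\mathcal R^0(\Pi)=\Pi^{\rm an}$. For admissible $\Pi$ we use two known facts.

- $\Pi^{\rm an}$ is admissible and dense in $\Pi$. For $H$ compact open, its dual is $D(H,E)\otimes_{\mathcal O_E[[H]]}\Pi^\vee$ [ST, Theorem 7.1].
- $\mathcal R^i(\Pi)=0$ for $i>0$ [Pan, Theorem 2.2.3].

Recall also that continuous maps between admissible locally analytic representations are strict with closed image [ST, §6].

### 2.2. Group cohomology and Lie algebra cohomology

Let $\mathfrak l$ be a Lie algebra, free of rank $s$ over $\mathbb Z_p$, with $[\mathfrak l,\mathfrak l]\subset p\mathfrak l$. Let $\mathcal U$ be the $p$-adic completion of its enveloping algebra, and let $Q=\exp(p^2\mathfrak l)\subset\mathcal U^\times$. Let $W$ be a $p$-adically complete $\mathcal U$-module without $p$-torsion. Restriction and antisymmetrization define maps from the bar complex:
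$$C^\bullet(Q,W)\longleftarrow\mathrm{Hom}_{\mathbb Z_p}(\mathcal U^{\otimes\bullet},W)\longrightarrow\mathrm{Hom}_{\mathbb Z_p}(\wedge^\bullet\mathfrak l,W).\tag{2}$$
They are functorial in $(\mathfrak l,W)$. The next lemma is Lazard's argument [La] with its denominators recorded; compare [HKN].

**Lemma 2.1.** *The cones of both maps in (2) have cohomology killed by $p^{2s}$.*

*Proof.* The completed bar and Chevalley–Eilenberg complexes are topologically free resolutions of $\mathbb Z_p$ over $\mathcal U$. So the second map is a homotopy equivalence.

Give $\Lambda=\mathbb Z_p[[Q]]$ the filtration induced by the $p$-adic filtration of $\mathcal U$. If $(X_i)$ is a basis of $\mathfrak l$ and $\epsilon$ is the symbol of $p$, then
$$\mathrm{gr}\,\Lambda=\mathbb F_p[\epsilon,\epsilon^2X_i]\subset\mathbb F_p[\epsilon,X_i]=\mathrm{gr}\,\mathcal U.$$
Lift the Koszul resolution of $\mathbb F_p[\epsilon]$ to a filtered free resolution $L_\bullet$ of $\mathbb Z_p$ over $\Lambda$, with $L_j$ generated in degree $2j$. The modules $L'_j=p^{-2j}\mathcal U\otimes_\Lambda L_j$ form a complex whose reduction modulo $p$ is the Koszul complex of the $X_i$. So $L'_\bullet$ is a free resolution of $\mathbb Z_p$ over $\mathcal U$.

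Up to homotopy equivalence, the first map in (2) is $\mathrm{Hom}_{\mathcal U}(L'_\bullet,W)\to\mathrm{Hom}_\Lambda(L_\bullet,W)$. This map is injective, with cokernel killed by $p^{2s}$. ∎

Consequently, for any sequence $(\mathfrak l_n,W_n)$ of fixed rank, the maps (2) give quasi-isomorphisms after taking completed direct sums and inverting $p$.

### 2.3. A criterion for non-admissibility

The graded method used here comes from [ST, §8]. The comparison with reduction modulo $\varpi$ at all large radii is used in the same way by Sorgdrager [So].

**Lemma 2.2.** *Let $\Pi$ be an admissible Banach representation of $G$, and let $\tau\in S$. If every element of $\mathfrak g_\tau$ satisfies a non-zero polynomial equation on $\Pi^{\rm an}$, then $\Pi$ is finite-dimensional.*

*Proof.* Let $H=1+p^2M_2(\mathcal O_F)$ and $\Lambda=\mathcal O_E[[H]]$. Write $\Pi^\vee=M[1/p]$, where $M=\Lambda^s/R$ has no $p$-torsion.

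Let $\theta_i\in\mathcal O_F$ lift an $\mathbb F_p$-basis of the residue field. The $\theta_i\pi^{-j}$, for $0\le j<e$, form a $\mathbb Z_p$-basis of a fractional ideal. So a suitable $F^\times$-multiple $(u_{ij})$ of their trace-dual basis is a basis of $p^2\mathcal O_F$. For each matrix unit $A$, put $b_{Aij}=\exp(u_{ij}A)-1\in\Lambda$. Then
$$X_A=\sum_{i,j}\tau(\theta_i\pi^{-j})\log(1+b_{Aij})$$
belongs to $\mathfrak g_\tau$.

Put $a_l=p^{l/e}$. For $N\ge2p$, let $v_N$ be the Gauss valuation on ordered power series in the $b_{Aij}$, with $v_N(p)=N$ and $v_N(b_{Aij})=a_j$. Commutators in $H$ are $p^2$-th powers. So for two generators $b,b'$, the element $bb'-b'b$ is a sum of words of weight at least $\min(N,p^2)>v_N(b)+v_N(b')$. Reordering words shows that $v_N$ is multiplicative and that $\mathrm{gr}\,\Lambda$ is a polynomial ring in the symbols $\epsilon$ of $\varpi$ and $x_{Aij}$ of $b_{Aij}$. The completion of $\Lambda[1/p]$ contains $D(H,E)$. The induced valuation $\bar v$ on $\Lambda/\varpi$ does not depend on $N$.

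Choose finitely many $f_t\in R$ whose reductions have leading forms generating $\mathrm{gr}(R/\varpi)\subset\mathrm{gr}(\Lambda/\varpi)^s$. For large $N$, each $f_t$ has the same leading form as $\bar f_t$. Given $f\in R$, write $\bar f=\sum\bar\lambda_t\bar f_t$ with $\bar v(\bar\lambda_t\bar f_t)\ge\bar v(\bar f)\ge v_N(f)$. Lift the $\bar\lambda_t$ without changing their valuations. Then $f-\sum\lambda_tf_t$ lies in $R\cap\varpi\Lambda^s=\varpi R$ and has valuation at least $v_N(f)$. Iterating gives
$$\mathrm{gr}(R[1/p])=\mathrm{gr}(R/\varpi)[\epsilon^{\pm1}].\tag{3}$$

Now take $l=j+ek$ large, and choose $N$ with $a_l-a_{l-1}<N/e<a_{l+1}-a_l$. The term $\tau(\pi)^{-j}b_{Aij}^{p^k}/p^k$ has valuation $a_l-lN/e$. By strict convexity of $(a_l)$, the leading form of $X_A$ is a unit times
$$\xi=\sum_i\overline{\tau(\theta_i)}\,x_{Aij}^{p^k}.$$
Moreover $v_N(X_A)/N\to-\infty$ as $l\to\infty$.

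Suppose that the polynomial $\varphi(X_A)$ kills $D(H,E)\otimes M$. Then it maps $\Lambda^s$ into the closure of $R[1/p]$. For large $l$ its leading form is a unit times $\xi^{\deg\varphi}$. By (3), $\xi$ acts nilpotently on $\mathrm{gr}(M/\varpi)$.

This holds for all $A$, all $j$ and all large $k$. Extract $p^k$-th roots for $d/e$ consecutive values of $k$. Since the Moore determinant of the $\bar\theta_i$ is non-zero, all $x_{Aij}$ vanish on the support of $\mathrm{gr}(M/\varpi)$. Hence $M/\varpi$ is finite. ∎

## 3. Representations of $\mathrm{GL}_2(F)$

### 3.1. Reminders on locally analytic inductions

We refer to [Sc] and [Br] for the following facts, and for the irreducibility statements of §1.2. The space $P(\chi)$ consists of the locally analytic sections of an equivariant line bundle on $\mathbf P^1(F)$. For $\tau\in J_1\setminus J$, there is an exact sequence
$$0\to I(\chi,J_1\setminus\tau)\to I(\chi,J_1)\xrightarrow{\ \partial_\tau^{k_\tau}\ }I(\chi_{\{\tau\}},J_1)\to0.\tag{4}$$
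So $I(\chi,J_1)$ is a successive extension of the $I(\chi_T)$ with $T\subset J_1\setminus J$. It is resolved by the Koszul complex of the $P(\chi_T)$ with $T\subset S\setminus J_1$.

### 3.2. Two de Rham complexes

Let $m$ run over the elements of $\mathbb N^S$ with $m_\tau\le w_\tau$ for $\tau\notin J$. Put
$$y_m^+=z^m,\qquad y_m^-=\eta(z)z^{-m},\qquad Y^+=\prod_mEy_m^+,\qquad Y^-=\bigoplus_mEy_m^-.$$
Formula (1) makes $Y^\pm$ into $(\mathfrak g,\bar B)$-modules. Let $\mu$ be the smooth character $|\delta/\alpha|_F$ of $\bar B$.

Identify $\bar B\backslash G$ with $\mathbf P^1(F)$ by $g\mapsto g^{-1}0$. A $(\mathfrak g,\bar B)$-module $Y$ defines an equivariant bundle with connection. Its de Rham complex $\Omega(Y)$ is the relative Lie algebra complex of $Y$-valued functions on $G$, on which $G$ acts by right translation. Along $\nu(x)=\left(\begin{smallmatrix}1&-x\\0&1\end{smallmatrix}\right)$, the sections of $\Omega(Y^\pm)$ are sums $\sum f_{m,T}(x)\,y_m^\pm\,dx_T$ with $T\subset S$. The differential is
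$$\nabla=\sum_\tau dx_\tau\wedge\Big(\frac{\partial}{\partial x_\tau}-\frac{\partial}{\partial z_\tau}\Big).$$

Define a multidegree $j\in\mathbb N^S$ by
$$j(y_m^+dx_T)=m+1_T,\qquad j(y_m^-dx_T)=m+1_{S\setminus T}.$$
Neither $\nabla$ nor $\bar B$ can decrease $|j|$ in the first case, or increase it in the second. We thus obtain two $G$-complexes of sections of bundles of finite rank:

- $\Omega^+$, the quotient of $\Omega(Y^+)$ by the terms with $|j|>r$;
- $\Omega^-$, the subcomplex of $\Omega(Y^-\otimes\mu)$ formed by the terms with $|j|<r$.

The next lemma is a form of Faltings's dual BGG construction [Fa].

**Lemma 3.1.** *There are $G$-equivariant quasi-isomorphisms $\mathcal K^\pm\to\Omega^\pm$.*

*Proof.* Up to a character, $Y^\pm$ is a tensor product over $\tau$, completed for the sign $+$. For $\tau\notin J$, the factor is in both cases the space of polynomials of degree at most $w=w_\tau$ in $z=z_\tau$. Take the product over $\tau$ of the following operators in one variable.

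- For $\tau\notin J$: $f\mapsto\sum_{m\le w}f^{(m)}(x)z^m/m!$ in degree $0$, and $f\mapsto f(x)z^wdx/w!$ in degree $1$.
- For $\tau\in J$ and the sign $+$: $f\mapsto\sum_mf^{(m)}(x)z^m/m!$ in degree $0$.
- For $\tau\in J$ and the sign $-$: $f\mapsto f(x)\,y_0^-dx$ in degree $1$.

Since $\nabla\sum_{m\le w}f^{(m)}z^m/m!=f^{(w+1)}z^wdx/w!$, these are maps of complexes. They are filtered if $P(\chi_T)$ and $P(\chi_T^*)$ are given degree $k_T$, so they respect the truncations.

The group $\bar B$ acts on the fibre of $P(\chi)$ at $0$, and on $y_0^+$ modulo higher terms, by $\chi(\alpha\delta)\eta(\alpha)$. It acts on the fibre of $P(\chi_\emptyset^*)$, and on $y_0^-dx_S\otimes\mu$, by $\chi(\alpha\delta)\eta(\delta)\varepsilon(\delta/\alpha)$. Multidegree $j$ multiplies these characters by $(\delta/\alpha)^{\pm j}$. Also, for $\tau\notin J$, Taylor series modulo $z^{w+1}$ and polynomials of degree at most $w$ are the same $\bar B$-module. Hence our maps are $\bar B$-equivariant at $x=0$. They commute with translations, so Frobenius reciprocity extends them $G$-equivariantly to $\mathbf P^1(F)$.

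On the graded pieces, the differential of $\Omega^\pm$ is $-\sum dx_\tau\wedge\partial/\partial z_\tau$. In one variable,
$$\partial y_m^+=m\,y_{m-1}^+,\qquad \partial y_m^-=(w-m)\,y_{m+1}^-.$$
The kernels and cokernels are spanned exactly by the leading terms of the operators above. So our maps are graded quasi-isomorphisms. The filtrations are finite, and the lemma follows. ∎

## 4. Lattices

### 4.1. A resolution of the completion

In this subsection $I=I(\chi,J_1)$. A *ball* is a $G$-translate of $\mathcal O_F\subset\mathbf P^1(F)$. Balls are the oriented edges of the Bruhat–Tits tree, and the complement $\bar D$ of $D$ is the opposite edge. Each ball is the disjoint union of $q$ maximal proper sub-balls, its *children*.

Fix $c\geq1$ so large that:

- on $1+\pi^c\mathcal O_F$, the character $\eta$ is a convergent power series in the $\tau((z-1)/\pi^c)$, congruent to $1$ modulo $\varpi$;
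- $\pi^c/p^2$ and all $\pi^cw_\tau/p^2$ are integral.

Let $\mathcal A\subset I$ consist of the functions supported on $\mathcal O_F$ and analytic on each $a+\pi^c\mathcal O_F$. Give it the Gauss norm in the variables $\tau((z-a)/\pi^c)$. The stabilizer of $\mathcal O_F$ acts isometrically on $\mathcal A$. So $\mathcal A(g\mathcal O_F)=g\mathcal A$ has a well-defined norm.

As for the coefficient systems of Schneider–Stuhler [SS], form $C=\bigoplus_D\mathcal A(D)$, with the supremum norm. Its completion $\widehat C$ is a unitary Banach representation of $G$. Let $U:C\to C$ restrict each component to the children of its ball. It is $G$-equivariant, and $\|U\|\le|\pi|^{-r}$. Each restriction map is compact.

Put $D_n=\pi^n\mathcal O_F$. For $n\ge1$, call the $K$-translates of $D_n$ the *small balls of level $n$*. Every other ball is the complement of a small one. Let $C^+\subset C$ be the sum over small balls, which is stable under $U$, and let $C^-=C/C^+$.

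**Lemma 4.1.** *Summation identifies $C/(1-U)C$ with $I$, and $\widehat C/\overline{(1-U)\widehat C}$ with $\widehat I$. In particular $\widehat I=0$ if $r<0$.*

*Proof.* On $C^-$, the operator $U$ lowers the level, so $1-U$ is bijective. The level $n$ part of $C^+$ is the space of elements of $I$ analytic on all small balls of level $n+c$. On these spaces $U$ is the inclusion, so the cokernel of $1-U$ is their inductive limit $I$. Finally, a $G$-map from $I$ to a unitary Banach representation is continuous if and only if it is bounded on $\mathcal A$, that is, on $C$. ∎

**Proposition 4.2.** *If $\chi$ is not special and $I=I(\chi)$, then $1-U$ is injective on $\widehat C$ with closed image.*

*Proof.* We must show that $1-U$ is bounded below on $C$. By irreducibility, either $I\to\widehat I$ is injective or $\widehat I=0$.

*First case: $I\to\widehat I$ is injective.* We use flows on the tree, as in [Vi]. Let $f\in C$ and $g=(1-U)f$. If $B_0,\dots,B_q$ are the balls issuing from a vertex, the parents of $B_i$ are the $\bar B_j$ with $j\ne i$. Hence, in $I$,
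$$\sum_ig_{B_i}=\sum_i(f_{B_i}-f_{\bar B_i}).$$
Sum this over the vertices on one side of an edge $\{D,\bar D\}$. The interior terms cancel. So $f_D-f_{\bar D}$ has norm at most $\|g\|$ in $\widehat I$.

Suppose that $\|f^{(n)}\|=1$ and $(1-U)f^{(n)}\to0$. After translation we may assume $\|f^{(n)}_D\|=1$ for a fixed $D$. The restriction maps are compact and $f^{(n)}-Uf^{(n)}\to0$. So, along a subsequence, $f_D^{(n)}$ and $f_{\bar D}^{(n)}$ converge, say to $f_D$ and $f_{\bar D}$. These have disjoint supports, so $f_D-f_{\bar D}\neq0$ in $I$. Its image in $\widehat I$ is zero, a contradiction.

*Second case: $\widehat I=0$.* We pass from surjectivity to injectivity through finite quotients, an idea familiar from direct finiteness and surjunctivity (see [Gr]).

Let $(e_i)$ be the orthonormal basis of monomials of $\mathcal A$. For all but finitely many $i$ we have $\|Ue_i\|\le1/2$, and we put $e_i'=e_i$. For the other $i$, the density of $(1-U)C$ gives $e_i'\in C$ with $\|e_i-(1-U)e_i'\|\le1/2$. Let $A=\sup\|e_i'\|$. By translation and successive approximation, every $f\in\widehat C$ has a preimage under $1-U$ of norm at most $A\|f\|$.

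The group $\mathrm{PGL}_2(F)$ has torsion-free cocompact discrete subgroups, and these are free [Ih]. Lift one of them to $\Gamma\subset G$. For $\Gamma'\subset\Gamma$ of finite index, the coinvariants $C_{\Gamma'}$ form a finite sum of copies of $\mathcal A$. On this space $U$ is compact, and $1-U$ is surjective with the same constant $A$. By the Fredholm alternative [Se], $1-U$ is bijective on $C_{\Gamma'}$, and its inverse has norm at most $A$.

Given $f\in C$, residual finiteness provides a $\Gamma'$ modulo which the balls in the support of $f$ are distinct. Then $f$ keeps its norm in $C_{\Gamma'}$, and $\|f\|\le A\|(1-U)f\|$. ∎

**Corollary 4.3.** *If $\chi$ is not special, the conclusion of Proposition 4.2 holds for every $I(\chi,J_1)$, and (4) remains exact after completion.*

*Proof.* Argue by induction on $|J_1\setminus J|$. Let $C',C,C''$ correspond to the three terms of (4), with the same $c$. The kernel of $\widehat C\to\widehat C''$ is $\widehat C'$. Its image contains $U\widehat C''$, because integration is bounded after shrinking discs. So the cones of $1-U$ on $\widehat C/\widehat C'$ and on $\widehat C''$ are quasi-isomorphic. Hence $1-U$ is injective with closed image on $\widehat C/\widehat C'$. It is so on $\widehat C'$, and therefore on $\widehat C$. The snake lemma gives exactness. ∎

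### 4.2. Passage to the boundary

From now on $I=I(\chi)$, with $\chi$ not special. Let $\mathcal C$ and $\mathcal C^\pm$ be the complexes given by $1-U$ on $\widehat C$ and $\widehat C^\pm$, in degrees $-1$ and $0$. By Proposition 4.2, $\mathcal C$ resolves $\widehat I$. So there is an exact sequence
$$\cdots\to\mathcal R^{i-1}(\mathcal C^-)\to\mathcal R^i(\mathcal C^+)\to\mathcal R^i(\widehat I)\to\mathcal R^i(\mathcal C^-)\to\cdots\tag{5}$$
Moving finitely many initial levels from $C^+$ to $C^-$ does not change (5), since $U$ is nilpotent on them. Each $g\in G$ takes small balls of large level to small balls. Hence (5) is $G$-equivariant.

We now simplify the coefficients. For $n\ge2c$, let $Y_n^+$ be the space of elements of $I$ supported and analytic on $D_{n-c}$. Define $Y_n^-$ in the same way with $\bar D_{n-c}$. They have orthogonal bases $(y_m^+)$ and $(y_m^-)$, and we normalize their Gauss norms by
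$$\|y_m^+\|_n=|\pi|^{-c|m|+n(|m|-r)},\qquad\|y_m^-\|_n=|\pi|^{(c+1)|m|+n(r-|m|)}.\tag{6}$$
The stabilizer of $D_n$ in $K$ acts isometrically on them. Translating by $K$ defines $Y^\pm(D)$ for each small ball $D$ of level $n$. Let $X_n^\pm$ be the sum of these spaces, and let $X^\pm=\widehat\bigoplus_nX_n^\pm$.

Restriction to the children defines $U:X_n^+\to X_{n+1}^+$. Restriction followed by summation over the children defines $U:X_{n+1}^-\to X_n^-$. Let $\mathcal X^\pm$ be the complexes given by $1-U$.

There are natural quasi-isomorphisms $\mathcal X^+\to\mathcal C^+$ and $\mathcal C^-\to\mathcal X^-$. For the first, restriction gives uniformly bounded maps from level $n$ of $X^+$ to level $n$ of $C^+$, and from there to level $n+2c$ of $X^+$. Both composites are $U^{2c}$, which is homotopic to the identity. For the second, $Y^-(D)$ is a direct summand of $\mathcal A(\bar D)$, with the same norm up to a fixed constant. On the kernel of the projection, $U$ is nilpotent.

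We may omit the levels below any given $n$. Then $\mathcal X^\pm$ is the direct sum, over the small balls $D$ of level $n$, of subcomplexes $\mathcal X^\pm(D)$ indexed by the balls contained in $D$. So $\mathcal R^i(\mathcal X^\pm)$ is the space of sections of a $G$-equivariant sheaf on $\mathbf P^1(F)$. Its stalk at $0$ is
$$\varinjlim_hH^i\big(H_h,\mathcal X^\pm(D_{eh})\widehat\otimes\mathcal O(\mathbb H_h)\big).\tag{7}$$

## 5. Proof of the main theorem

### 5.1. The outward and inward parts

**Proposition 5.1.** *There are $G$-equivariant topological isomorphisms*
$$\mathcal R^i(\mathcal C^+)\simeq H^i(\Omega^+),\qquad\mathcal R^{i-1}(\mathcal C^-)\simeq H^i(\Omega^-).$$

*Proof.* We first compute (7). Fix $h$ large, and keep only the balls contained in $D_{eh}$. Constants may depend on $h$, but not on $n$.

*Step 1: Shapiro's lemma.* For $n\geq eh$, the group $H_h$ is transitive on the balls of level $n$ in $D_{eh}$. The stabilizer of $D_n$ is
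$$Q_n=\exp(p^2\mathfrak l_n),\qquad\mathfrak l_n=p^{h-2}\begin{pmatrix}\mathcal O_F&\pi^{n-eh}\mathcal O_F\\ \mathcal O_F&\mathcal O_F\end{pmatrix}.$$
So $X_n^\pm=\mathrm{Ind}_{Q_n}^{H_h}Y_n^\pm$. Put $W_n=Y_n^\pm\widehat\otimes\mathcal O(\mathbb H_h)$. Shapiro's map is a quasi-isomorphism on unit balls. We may therefore replace the cochains of $H_h$ by $\widehat\bigoplus_nC^\bullet(Q_n,W_n)$. For the sign $+$, the operator $U$ becomes restriction from $n$ to $n+1$.

*Step 2: passage to the Lie algebra.* The lattice $\mathfrak l_n$ preserves the unit ball of $W_n$. This is clear on $\mathcal O(\mathbb H_h)$. On $Y_n^\pm$, the upper right entry acts through the $\partial_\tau$, and the claim follows from (6) and the choice of $c$. The elements of $\bar{\mathfrak b}$ have norms bounded independently of $n$, so for them it suffices that $h$ be large.

By Lemma 2.1, we may replace $\widehat\bigoplus_nC^\bullet(Q_n,W_n)$ by $\widehat\bigoplus_nC^\bullet(\mathfrak g,W_n)$, where the $n$-th term is normed using $\mathfrak l_n$. For the sign $+$, the map $1-U$ becomes
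$$(\phi_n)\mapsto(\phi_n-\phi_{n-1}).\tag{8}$$

For the sign $-$, put $X_n'=\mathrm{Ind}_{Q_{n+1}}^{H_h}Y_n^-$. Let $\rho:X^-_{n+1}\to X_n'$ be restriction, $\Delta:X_n^-\to X_n'$ the diagonal and $\Sigma:X_n'\to X_n^-$ the sum. Then $U=\Sigma\rho$ and $\Sigma\Delta=q$, so
$$1-U=\Sigma\,(q^{-1}\Delta-\rho).$$
Under Shapiro's map, $\Delta$ is restriction from $Q_n$ to $Q_{n+1}$. On Lie algebra cochains this is the identity, between uniformly equivalent norms. So $\Delta$, and hence $\Sigma$, induces a quasi-isomorphism on the completed sums of cochains. We may thus replace $1-U$ by $q^{-1}\Delta-\rho$, which becomes
$$(\phi_n)\mapsto(q^{-1}\phi_n-\phi_{n+1}).\tag{9}$$
All these replacements are made by maps of complexes.

*Step 3: the Poincaré lemma along $\bar B$.* The complex $C^\bullet(\mathfrak g,W_n)$ consists of the $Y_n^\pm$-valued forms on $\mathbb H_h$, with differential $d-dg\,g^{-1}$. Write $g=\bar b\,\nu(x)$. This identifies $\mathbb H_h$ with a product of polydiscs $\bar{\mathbb B}_h\times\mathbb D_h$.

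By (1), $\bar{\mathbb B}_h$ acts analytically and isometrically on $Y_n^\pm$. The substitution $\phi=\bar b\,\phi'$ turns the differential into $d-d\nu\,\nu^{-1}$. Thus
$$C^\bullet(\mathfrak g,W_n)\simeq\Omega^\bullet(\bar{\mathbb B}_h)\,\widehat\otimes\,\Omega_n,\qquad\Omega_n=\big(\Omega^\bullet(\mathbb D_h)\widehat\otimes Y_n^\pm,\nabla\big).$$
We have $dg\,g^{-1}=\mathrm{Ad}(\bar b)(\bar b^{-1}d\bar b+d\nu\,\nu^{-1})$, and $\mathrm{Ad}(\bar b)$ preserves the lattice generated by $\mathfrak l_n$ in each $\mathfrak g_\tau$. So, up to uniform constants, the norm on the first factor is independent of $n$, and on the second factor
$$\|dx_T\|_n=|\pi|^{n|T|}.\tag{10}$$

Restriction from $\bar{\mathbb B}_h$ to $\bar{\mathbb B}_{h+1}$ is homotopic to evaluation at $1$. The homotopy is bounded, independent of $n$, and commutes with (8) and (9). In the limit (7), we may therefore replace $C^\bullet(\mathfrak g,W_n)$ by its subcomplex $\Omega_n$ of cochains relative to $\bar{\mathfrak b}$.

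*Step 4: the shift operators.* Consider the coefficient of $y_m^\pm dx_T$ in $\widehat\bigoplus_n\Omega_n$. It is a sequence in $\mathcal O(\mathbb D_h)$, and (8) and (9) act on each such sequence separately. Put $\kappa=r-|j(y_m^\pm dx_T)|$. Only finitely many pairs $(m,T)$ have $\kappa\ge0$.

For the sign $+$, formulas (6) and (10) give the sequences $(a_n)$ with $\|a_n\|\,|\pi|^{-n\kappa}\to0$. The map is $(a_n)\mapsto(a_n-a_{n-1})$.

- If $\kappa<0$, it is bijective, with inverse of norm $1$.
- If $\kappa\ge0$, it is injective, and $(a_n)\mapsto\sum a_n$ identifies its cokernel with $\mathcal O(\mathbb D_h)$.

Let $\Omega_h^\pm$ be the complex of sections of $\Omega^\pm$ analytic on $\mathbb D_h$. Truncation followed by summation is thus a quasi-isomorphism from the cone of (8) to $\Omega_h^+$.

For the sign $-$, write the coefficient as $q^{-n}a_n$. Since $v(q)=d$, the condition is $\|a_n\|\,|\pi|^{n\kappa}\to0$. Up to a constant factor, the map is $(a_n)\mapsto(a_n-a_{n+1})$.

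- If $\kappa\le0$, it is bijective. The inverse is given by tail sums and has norm $1$.
- If $\kappa>0$, partial sums show that it is surjective. Its kernel consists of the constant sequences.

So $\phi\mapsto(q^{-n}\phi)_n$ is a quasi-isomorphism from $\Omega_h^-[1]$ to the cone of (9).

These maps are compatible with increasing $h$ and with omitting initial levels. They give the required isomorphisms $\theta_0$ between the stalks at $0$.

*Step 5: equivariance and gluing.* Let $\bar b\in\bar B$ and $s=v(\alpha/\delta)$. For large $n$, the element $\bar b$ maps $D_n$ to $D_{n+s}$, and $Y_n^\pm$ isometrically to $Y_{n+s}^\pm$. The maps in Steps 1 and 2, and the inclusion of relative cochains, commute with conjugation by $\bar b$. Summation over $n$ is unaffected by the shift. The sequence $(q^{-n}\phi)_n$ is sent to $(q^{-n}q^s\,\bar b\phi)_n$, and $q^s=\mu(\bar b)$. Hence $\theta_0$ is $\bar B$-equivariant. It therefore extends to a $G$-equivariant family of isomorphisms $\theta_x$ between the stalks at all points $x$.

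By construction, $\theta_0$ is the limit of maps $\theta^{(h)}$ from the cohomology of $\Omega_h^\pm$ to the $h$-th term of (7). These commute with right translation by $H_h$. For a class $\phi$ and $u\in H_h$, we get
$$\theta_{u0}(\phi_{u0})=u\,\theta_0\big((u^{-1}\phi)_0\big)=(\theta^{(h)}\phi)_{u0}.$$
So the $\theta_x$ take local sections to local sections, and define an isomorphism of sheaves. Taking global sections is exact on the profinite set $\mathbf P^1(F)$, which gives the stated isomorphisms.

They are continuous, because the $\theta^{(h)}$ come from bounded maps and quasi-isomorphisms of Banach complexes. Their inverses are obtained in the same way from restriction to $\bar b=1$ in Step 3, which is bounded and commutes with the translations $\nu(x)$. So the inverses are continuous as well. ∎

### 5.2. End of the proofs

*Proof of Theorem 1.2.* Combine (5), Proposition 5.1 and Lemma 3.1. An element $f\in I$ gives the $0$-cocycle $g\mapsto gf$, whose value at $\nu(x)$ is $f(x+z)$. This is the Taylor expansion used in Lemma 3.1, which proves the last assertion. ∎

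*Proof of Theorem 1.1.* We have $H^0(\mathcal K^+)=I(\chi,J')$. A term of $\mathcal K^-$ in degree $0$ would require $J=\emptyset$ and $k_S<r$, which (H) excludes. So $I(\chi,J')\to\widehat I^{\,\rm an}$ is injective. The terms of $\mathcal K^-$ in degree $1$ are indexed by the distinguished embeddings. This proves (i).

Let $\sigma$ be distinguished. Each of the conditions $k_T\le r$ and $k_T<r$ then holds exactly when $T\subset S\setminus\sigma$. By §3.1, $\mathcal K^+$ resolves $I(\chi,\{\sigma\})$ and $\mathcal K^-[1]$ resolves $I(\chi^*_{S\setminus\sigma},\{\sigma\})$. This gives the exact sequence in (ii). It does not split: $\chi^*_{S\setminus\sigma}$ has negative slope, so by Lemma 4.1 the quotient has no non-zero continuous $G$-map to $\widehat I$. ∎

*Proof of Corollary 1.4.* By Theorem 1.1 and (4), the constituents of $\widehat I_2^{\,\rm an}/I_2$ have the form $I(\chi')$ with $\chi'$ of negative slope. Such characters are not special, since special characters have slope at least $0$. So these constituents are irreducible and have zero completion.

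None of them is isomorphic to $I_1$. Hence every continuous $G$-map $I_1\to\widehat I_2$ lands in $I_2$, and it is continuous into $I_2$ by the closed graph theorem. This proves the first assertion. If $J=\emptyset$, each of the additional constituents has a weight $-w_\tau-2<0$, and so has no locally algebraic vectors. This proves the second. ∎

*Proof of Theorem 1.3.* Suppose $r=0$. The supremum norm on the induction is then $G$-invariant. Any function of supremum norm less than $1$ has Gauss norm at most $1$ on all sufficiently small discs. By Lemma 4.1, $\widehat I$ is the closure of $I$ in the continuous induction, which is admissible.

Suppose $r>0$. There are two cases.

- *Every $\tau\notin J$ satisfies $k_\tau\ge r$.* Then $\mathcal K^-$ is $P(\chi_\emptyset^*)$, placed in degree $d$. By (H), $\mathcal K^+$ has no term in degree $d$. So $\mathcal R^{d-1}(\widehat I)$ maps onto $P(\chi_\emptyset^*)$. As $d>1$, $\widehat I$ is not admissible, by §2.1.
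- *Some $\tau\notin J$ satisfies $k_\tau<r$.* Then $\tau\notin J'$. By Theorem 1.1, $\widehat I^{\,\rm an}$ is built from at most two representations whose elements are locally polynomial of degree at most $w_\tau$ in $z_\tau$. On each of them $U(\mathfrak g_\tau)$ acts through a finite-dimensional quotient. Since $\widehat I$ is infinite-dimensional, Lemma 2.2 shows that it is not admissible.

Finally, let $\Pi\subset\widehat I$ be a non-zero admissible closed subrepresentation. Then $\Pi^{\rm an}$ is non-zero, and has finite length by Theorem 1.1. An irreducible subrepresentation of it has non-zero completion. By the proof of Corollary 1.4, this subrepresentation is $I$. As $I$ is dense, $\Pi=\widehat I$, a contradiction. ∎

### 5.3. Examples

**The field $\mathbb Q_p$.** The unique embedding is distinguished as soon as $r>0$. Theorem 1.1 gives
$$0\to P(\chi)\to\widehat I^{\,\rm an}\to P(\omega\varepsilon\chi^{-1})\to0.$$
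This recovers the theorem of [Li, LXZ, Co2] for non-special $\chi$.

**Generic weights.** Let $J=S$, $r>0$ and $d\ge2$. Then $\widehat I^{\,\rm an}=I=P(\chi)$ and $\mathcal R^{d-1}(\widehat I)=P(\omega\varepsilon\chi^{-1})$. All other $\mathcal R^i(\widehat I)$ vanish.

**Locally $F$-analytic principal series.** Let $d\ge2$, let $\chi$ and $\eta$ be locally $\sigma$-analytic, and suppose $w_\sigma\notin\mathbb N$.

- If $0\le r<1$, then $\widehat I^{\,\rm an}=P(\chi)$.
- If $1\le r\le d-1$, then $\widehat I^{\,\rm an}=I$.
- If $r>d-1$, then $\widehat I^{\,\rm an}$ is a non-split extension of $I(\chi\eta\sigma|\cdot|_F,\{\sigma\})$ by $I$.

The last extension has the shape of the representations that Colmez [Co3] attaches to triangulable Lubin–Tate $(\varphi,\Gamma)$-modules.

**The crystalline case.** Let $I$ be the locally algebraic representation of a generic crystalline representation with Hodge–Tate gaps $k_\tau$ and Frobenius eigenvalues of valuations $r\le k_S-r$. Then $\widehat I^{\,\rm an}$ has $2^{|J'|}$ constituents, and one more if some $k_\sigma$ exceeds $k_S-r$. The condition $k_T\le r$ which defines $\mathcal K^+$ is the inequality that weak admissibility imposes when the Hodge line equals the first Frobenius eigenline for all $\tau\in T$.
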